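\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\M}{\mathbf M}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Mbar}{\overline{\mathcal M}}

\title{Tori of Dehn Twists and the Homology of Finite Index Subgroups of the Mapping Class Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Suitable powers of the Dehn twists about $k$ disjoint curves span a $k$-torus in the classifying space of any finite index subgroup $\Gamma$ of the genus $g$ mapping class group. Putman and Bridson proved that this torus is rationally null-homologous when $k=1$ and $g\geq 3$. We prove that it is rationally null-homologous whenever $0<k<2g-3$, for every $\Gamma$ and any number of punctures. For the mapping class group itself the range is $0<k<3g-3$, and the result applies to all abelian subgroups. It follows that Morita's construction of unstable cycles, which Conant showed to be nontrivial in genus one, gives nothing in genus $g\geq2$ unless there are at least $2g-2$ punctures.
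\end{abstract}

\section{Introduction}
The stable rational homology of the mapping class group is known \cite{MW}, but the Euler characteristic \cite{HZ} shows that it is a tiny part of the whole. The simplest way to look for more is to take $k$ commuting mapping classes and push forward the fundamental class of $\Z^k$. Such \emph{abelian cycles} account for several of the unstable classes that can be written down. Using Kontsevich's theorem \cite{Kon}, Morita \cite{Mor08} extracted cycles from the abelianization of a Lie algebra of symplectic derivations, and Conant \cite{Con} proved that they are nonzero classes in genus one. As we explain below, they are tori of Dehn twists. Morita's cycles for $\operatorname{Out}(F_n)$ are abelian too \cite{CHKV}, and Kupers, Miller and Patzt have recently shown that they are all nonzero (see \cite{GVW}).

This paper shows that there is a large range of degrees in which the method cannot succeed. Let $\M^m_g$ be the pure mapping class group of a genus $g$ surface with $m$ punctures, and let $\Gamma$ be any subgroup of finite index. Powers of the twists about disjoint curves $c_1,\dots,c_k$ define a class $\tau(c_1,\dots,c_k)\in H_k(\Gamma;\Q)$. Our main result, Theorem~\ref{main}, is that
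$$\tau(c_1,\dots,c_k)=0\qquad\text{for all }0<k<2g-3 .$$
Equivalently, in these degrees the cohomology $H^k$ of a finite cover of the moduli space of curves has no part of weight $2k$.

For $\Gamma=\M^m_g$ and $g\geq2$ we prove more (Theorem~\ref{full}): for every homomorphism $\Z^k\to\M^m_g$, the map
$$H_k(\Z^k;\Q)\longrightarrow H_k(\M^m_g;\Q)\quad\text{is zero when }0<k<3g-3.$$
On a closed surface the only possible nonzero abelian cycles of positive degree are therefore combinations of the tori of pants decompositions. By the work of Chan, Galatius and Payne \cite{CGP}, these span the dual of the top homology of Kontsevich's commutative graph complex. This is nonzero for $g=3,6,10$, so the bound $3g-3$ cannot be raised.

The case $k=1$ of the main result is due to Putman \cite{Put} and Bridson \cite{Bri}. Their theorem kills any twist torus that leaves a piece of genus at least three uncut, and so it covers the range $k<g/2-1$. For the whole group, Morita \cite{Mor88} proved that the stable classes vanish on amenable subgroups. Corollary~\ref{amenable} extends this to all classes of positive degree below $3g-3$. For closed surfaces, the case $k=3g-4$ of Theorem~\ref{full} concerns the weight two cohomology with compact support studied by Payne and Willwacher \cite{PW}.

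The proof is a positivity argument. The values of a cohomology class on twist tori form a function on the boundary strata of a compactified moduli space. We weight each stratum by the \emph{square} of this function. The resulting effective cycle meets the boundary divisor non-negatively, whereas the boundary divisor is negative in all directions in which the Hodge class vanishes. The sum of squares identity is of the kind introduced by Garland \cite{Gar}, and the conclusion is akin to the semipurity of links in Hodge theory \cite{DS}.

Section 2 sets up twist cycles and collects what we need about the boundary of moduli space. Section 3 proves the vanishing theorems, and Section 4 applies them to Morita's construction.

We leave two questions open. In genus two the bound $2g-3$ is sharp, since the level two subgroup maps onto $\M^6_0$, where powers of twists survive in the abelianization. We have not been able to decide whether it is sharp in higher genus.

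\medskip
{\bf Question:} If $g\geq3$, can a finite index subgroup have a nonzero twist cycle of degree $k$ with $2g-3\leq k<3g-3$?

\medskip
{\bf Question:} In which degrees does $\operatorname{Out}(F_n)$ have nonzero abelian cycles?

\section{Twist cycles and boundary strata}
Unless stated otherwise, $S$ is an oriented surface of genus $g\geq 2$ with $m\geq0$ punctures, and $\Gamma\subset\M^m_g$ has finite index. Fix $N\geq1$ such that $\Gamma$ contains the $N$th power of every Dehn twist. The index of the normal core of $\Gamma$ will do. If $P$ is a surface with boundary and punctures, $\M(P)$ denotes the group of mapping classes that fix the boundary and the punctures pointwise. It is generated by Dehn twists.

\begin{definition}\hspace{1em}
\begin{enumerate}
\item A \emph{curve} is the isotopy class of a simple closed curve in $S$ that bounds neither a disc nor a once-punctured disc. A \emph{$k$-multicurve} $c=(c_1,\dots,c_k)$ is an ordered list of distinct, pairwise disjoint curves. Its \emph{pieces} are the components obtained by cutting $S$ along it.

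\item The elements $T_{c_1}^N,\dots,T_{c_k}^N$ define a homomorphism $\Z^k\to\Gamma$. The \emph{twist cycle} $\tau(c)\in H_k(\Gamma;\Q)$ is $N^{-k}$ times the image of the standard generator of $H_k(\Z^k)$.

\item A \emph{disc curve} is a curve that bounds a disc once the punctures are filled in.

\item The \emph{core} $\bar c$ of $c$ is the unordered multicurve on the closed surface of genus $g$ obtained by filling in the punctures, discarding the disc curves, and identifying curves that have become isotopic. We write $|\bar c|$ for the number of its curves.
\end{enumerate}
\end{definition}

The class $\tau(c)$ does not depend on $N$. It depends only on the $\Gamma$-orbit of $c$, and it is alternating in the curves.

Let $U$ be the quotient orbifold of Teichm\"uller space by $\Gamma$, so that $H^*(U;\Q)=H^*(\Gamma;\Q)$. We compactify it as follows. (See \cite{ACG} for the facts about moduli space used here.) Near a stable curve with $l$ nodes, $\Mbar_{g,m}$ has an orbifold chart in which the boundary is $q_1\cdots q_l=0$. A small loop around $q_i=0$ is the twist about the curve pinched at the $i$th node. Substitute $q_i=t_i^N$, and enlarge the local group by the $N$th roots of unity acting on each $t_i$. This gives a new compact complex orbifold with the same interior. The loop around $t_i=0$ is the $N$th power of a twist, which lies in every conjugate of $\Gamma$. Hence the covering $U\to\mathcal M_{g,m}$ extends to a finite unramified covering of the new orbifold.

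We call the total space of this covering $X$. It is a compact complex orbifold with a finite map to $\Mbar_{g,m}$, and $D=X\setminus U$ is a divisor with normal crossings. Cohomology has rational coefficients throughout, and integrals are taken in the orbifold sense.

\begin{definition}\hspace{1em}
\begin{enumerate}
\item Let $X_k$ be the space of points of $X$ equipped with an ordered list of $k$ distinct local branches of $D$ through the point. It is a compact complex orbifold of dimension $3g-3+m-k$, immersed in $X$. The symmetric group $\mathfrak S_k$ acts on it by reordering the branches.

\item The curves pinched along the listed branches form a $k$-multicurve. Its $\Gamma$-orbit is constant on each component of $X_k$, and we call it the \emph{type} of the component. Every orbit occurs as a type.
\end{enumerate}
\end{definition}

The map $\partial\colon X_k\to X_{k-1}$ that forgets the last branch is a proper immersion of codimension one. So it has a Gysin map $\partial_*\colon H^0(X_k)\to H^2(X_{k-1})$. The following is Deligne's description of the complement of a normal crossing divisor \cite[Section 3]{Del}. With rational coefficients it applies to orbifolds as well (compare \cite{CGP}).

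\begin{theorem}[Deligne]\label{deligne}
In the Leray spectral sequence of $U\subset X$, the term $E_2^{a,k}$ is the alternating part of $H^a(X_k)$, and $d_2$ is a nonzero multiple of the Gysin map $\partial_*$. The edge map $H^k(U)\to E_2^{0,k}$ evaluates a class on the small tori $|t_1|=\dots=|t_k|=\varepsilon$, and its kernel is the part of weight less than $2k$.
\end{theorem}

The small torus at a component of type $c$ represents $N^k\tau(c)$, up to a sign depending only on $k$. Thus the span of the twist cycles in $H_k(\Gamma;\Q)$ is dual to $\operatorname{Gr}^W_{2k}H^k(U)$. Our proofs use only the following topological consequence.

\begin{prop}\label{residue}
Let $k\geq1$ and $u\in H^k(\Gamma;\Q)$. Let $x\in H^0(X_k)$ take the value $x(c)=\langle u,\tau(c)\rangle$ on the components of type $c$. Then $\partial_*x=0$ in $H^2(X_{k-1})$.
\end{prop}
\begin{proof}
The image of the edge map lies in the kernel of $d_2$.
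\end{proof}

Geometrically, take a closed surface in $X_{k-1}$ that crosses the deeper strata transversally, and remove a disc at each crossing. The bundle of small $(k-1)$-tori over what remains lies in $U$, and it bounds the $k$-tori at the crossings.

We also need one fact from algebraic geometry. Let $\lambda$ be the first Chern class of the Hodge bundle on $\Mbar_g$, and let $\delta$ be the class of the boundary divisor of the orbifold $\Mbar_g$.

\begin{theorem}[Cornalba and Harris \cite{CH}]\label{ample}
The class $a\lambda-\delta$ is ample for every rational $a>11$.
\end{theorem}

In particular $\kappa=12\lambda-\delta$ is ample, and $\lambda$ is nef.

\begin{lemma}\label{hodge}
Let $b$ be a multicurve with $p\geq1$ curves on the closed surface of genus $g$. Let $V(b)\subset\Mbar_g$ be the corresponding closed stratum, of dimension $j=3g-3-p$. If $\int_{V(b)}\lambda^j\neq0$, then every piece of $b$ is a pair of pants or a one-holed torus, and exactly $j$ of them are tori. In particular $p\geq 2g-3$.
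\end{lemma}
\begin{proof}
The stratum is the image of a finite gluing map from a product of spaces $\Mbar_{h,l}$, one for each piece, and $l\geq1$ in every factor. The class $\lambda$ pulls back to the sum of the Hodge classes of the factors. The Hodge class of $\Mbar_{h,l}$ is in turn pulled back from a point if $h=0$, from $\Mbar_{1,1}$ if $h=1$, and from $\Mbar_h$ if $h\geq2$. The top power of $\lambda$ therefore vanishes unless all of these forgetful maps preserve dimension. This leaves only $(h,l)=(0,3)$ and $(1,1)$. The number of factors $\Mbar_{1,1}$ is then $j$, and it is at most $g$.
\end{proof}

\section{The vanishing theorems}
Fix $k\geq1$ and $u\in H^k(\Gamma;\Q)$, and suppose that the function $x(c)=\langle u,\tau(c)\rangle$ is not identically zero. We will find a multicurve of a very special shape on which $x$ is nonzero. The first step is to set the disc curves aside. For closed surfaces there are none, and then $r=0$ and $Y_l=X_l$ below.

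\begin{definition}\hspace{1em}
\begin{enumerate}
\item Let $r$ be the largest number of disc curves in a multicurve $c$ with $x(c)\neq0$, and let $s=k-r$.

\item Let $Y_l\subset X_{r+l}$ be the union of the components whose type consists of $r$ disc curves followed by $l$ curves that are not disc curves.

\item For $1\leq i\leq l$, let $\partial_i\colon Y_l\to Y_{l-1}$ forget the $i$th of the last $l$ branches. Let $\nu_i\in H^2(Y_l)$ be the first Chern class of the normal bundle of that branch.
\end{enumerate}
\end{definition}

The restriction of $x$ to $Y_s$ is nonzero and is alternating in the last $s$ branches. Suppose that $s\geq1$. A component of $X_k$ lying over $Y_{s-1}$ either belongs to $Y_s$ or has $r+1$ disc curves, and in the second case $x$ vanishes on it. So Proposition~\ref{residue} gives
\begin{equation}\label{harmonic}
(\partial_s)_*x=0\quad\text{in }H^2(Y_{s-1}).
\end{equation}
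We use the same letter for a class on $\Mbar_g$, $\Mbar_{g,m}$ or $X$ and for its pullback to any $Y_l$. Let $d$ be the complex dimension of $Y_s$.

\begin{lemma}\label{square}
Suppose that $s\geq1$ and $d\geq1$. For every $\Omega\in H^{2d-2}(X)$,
$$\int_{Y_s}x^2\,\delta\,\Omega=\frac{N}{s+1}\int_{Y_{s+1}}\Big(\sum_{i=1}^{s+1}(-1)^i\partial_i^*x\Big)^2\,\Omega .$$
\end{lemma}
\begin{proof}
Put $y_i=(-1)^i\partial_i^*x$, a locally constant function on $Y_{s+1}$. Because $x$ is alternating, exchanging the branches $i$ and $i+1$ sends $y_i$ to $-y_{i+1}$, sends $y_{i+1}$ to $-y_i$, and changes the sign of every other $y_l$. Reordering the branches does not change $\Omega$. Hence the numbers
$$\alpha=\int_{Y_{s+1}}y_i^2\,\Omega,\qquad \beta=\int_{Y_{s+1}}y_iy_l\,\Omega\quad(i\neq l)$$
do not depend on the indices. The right side of the asserted identity is therefore $N(\alpha+s\beta)$.

To compute the left side, we use twice the rule for restricting a weighted normal crossing divisor to a stratum. A branch that contains the stratum contributes the Chern class of its normal bundle, and any other branch contributes its transverse intersection with the stratum.

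First apply the rule to $\delta$. Its pullback to $\Mbar_{g,m}$ is the sum, with multiplicity one, of the boundary divisors that do not come from disc curves. Since $q_i=t_i^N$, its pullback to $X$ is $N$ times the corresponding part of $D$. So on $Y_s$ we have
\begin{equation}\label{delta}
\delta=N\big(\nu_1+\dots+\nu_s+(\partial_{s+1})_*1\big).
\end{equation}
By the projection formula,
$$\int_{Y_s}x^2\,\big((\partial_{s+1})_*1\big)\,\Omega=\int_{Y_{s+1}}(\partial_{s+1}^*x)^2\,\Omega=\alpha .$$

Next apply the rule to the divisor $(\partial_s)_*x$ on $Y_{s-1}$, pulling it back along $\partial_s\colon Y_s\to Y_{s-1}$. The $s$th listed branch has weight $x$. The transverse branches are parametrized by $Y_{s+1}$. The weight of such a branch is the value of $x$ when it replaces the $s$th listed branch, which is $\partial_s^*x$. By \eqref{harmonic},
$$0=x\,\nu_s+(\partial_{s+1})_*\partial_s^*x\quad\text{in }H^2(Y_s).$$
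Multiplying by $x\,\Omega$ and integrating, we obtain
$$\int_{Y_s}x^2\,\nu_s\,\Omega=-\int_{Y_{s+1}}(\partial_{s+1}^*x)(\partial_s^*x)\,\Omega=\beta .$$
The function $x^2$ is symmetric in the last $s$ branches, so the same holds with any $\nu_i$ in place of $\nu_s$. By \eqref{delta}, the left side is also $N(\alpha+s\beta)$.
\end{proof}

\begin{prop}\label{tails}
If $s\geq1$, there is a multicurve $c$ with $x(c)\neq0$ whose core cuts the closed surface into pairs of pants and exactly $3g-3-|\bar c|$ one-holed tori. In particular $k\geq|\bar c|\geq2g-3$.
\end{prop}
\begin{proof}
Let $p$ be the least value of $|\bar c|$ over the types $c$ of components of $Y_s$ with $x(c)\neq0$. Since $s\geq1$, we have $p\geq1$. Put $j=3g-3-p$. A component of $Y_s$ of type $c$ maps onto the stratum $V(\bar c)\subset\Mbar_g$, so $d\geq j$. Choose an ample class $A$ on $\Mbar_{g,m}$, and define
$$I_t=\int_{Y_s}x^2\,\lambda^t\kappa^{j-t}A^{d-j},\qquad 0\leq t\leq j .$$

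Consider a component of type $c$ with $x(c)\neq0$. If $|\bar c|>p$, then $V(\bar c)$ has dimension less than $j$, and the component contributes nothing to $I_t$. If $|\bar c|=p$, its contribution is $\int_{V(\bar c)}\lambda^t\kappa^{j-t}$ multiplied by $x(c)^2$ and by the integral of $A^{d-j}$ over a general fibre. The last factor is positive, because the component is finite over its image in $\Mbar_{g,m}$. As $\kappa$ is ample, it follows that $I_0>0$.

For $0\leq t<j$, apply Lemma~\ref{square} with $\Omega=\lambda^t\kappa^{j-t-1}A^{d-j}$. This is a product of nef classes on $\Mbar_{g,m}$, so its integral over every component of $Y_{s+1}$ is non-negative. Since $\delta=12\lambda-\kappa$, the lemma gives
$$12I_{t+1}-I_t=\int_{Y_s}x^2\,\delta\,\Omega\ \geq\ 0 .$$
Hence $I_j\geq12^{-j}I_0>0$. So some $c$ with $x(c)\neq0$ and $|\bar c|=p$ has $\int_{V(\bar c)}\lambda^j\neq0$, and Lemma~\ref{hodge} finishes the proof.
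\end{proof}

The main theorem follows.

\begin{theorem}\label{main}
Let $g\geq2$ and $m\geq0$, and let $\Gamma$ be any subgroup of finite index in $\M^m_g$.
\begin{enumerate}
\item If $0<k<2g-3$, then every twist cycle in $H_k(\Gamma;\Q)$ is zero. Equivalently, $\operatorname{Gr}^W_{2k}H^k(\Gamma;\Q)=0$.
\item If $m=0$ and $2g-3\leq k\leq3g-3$, then every twist cycle in $H_k(\Gamma;\Q)$ is a linear combination of the twist cycles of multicurves whose pieces are pairs of pants and $3g-3-k$ one-holed tori.
\end{enumerate}
\end{theorem}
\begin{proof}
For (1), we have $g\geq3$. If some twist cycle is nonzero, choose $u$ which does not vanish on it. Proposition~\ref{tails} forces $s=0$, so there is a multicurve $c$ consisting only of disc curves with $\tau(c)\neq0$.

One piece $P$ of $c$ has genus $g$. Order the curves so that $c_k$ is a boundary curve of $P$. The twists about $c_1,\dots,c_{k-1}$ commute with the image of $\M(P)$. So their $N$th powers give a homomorphism $\Z^{k-1}\times\Gamma_P\to\Gamma$, where $\Gamma_P$ is the preimage of $\Gamma$ in $\M(P)$. The class $\tau(c)$ is a multiple of the image of $[\Z^{k-1}]\times[T_{c_k}^N]$.

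Putman's theorem \cite{Put} states that on a surface of genus at least three, with any number of punctures and boundary components, a power of a Dehn twist is zero in the first rational homology of any finite index subgroup containing it. Thus $[T_{c_k}^N]=0$ in $H_1(\Gamma_P;\Q)$, and $\tau(c)=0$. This is a contradiction. The statement about weights follows from Theorem~\ref{deligne}.

For (2), we have $s=k\geq1$ and $\bar c=c$. By Proposition~\ref{tails}, a cohomology class that vanishes on the twist cycles of the stated form vanishes on all twist cycles. This is the assertion.
\end{proof}

In the whole mapping class group, one-holed tori can be excluded as well.

\begin{lemma}\label{planar}
Let $\Gamma=\M^m_g$ and $k\geq1$. If some piece of a $k$-multicurve $c$ has positive genus, then $\tau(c)=0$.
\end{lemma}
\begin{proof}
Order the curves so that $c_k$ lies on the boundary of that piece. Let $Q$ be the piece of $(c_1,\dots,c_{k-1})$ containing $c_k$. It has genus $h\geq1$. The quotient of $\M(Q)$ by its boundary twists is a group $\M^l_h$, and $H_1(\M^l_h;\Q)=0$ for all $h\geq1$ and $l\geq 0$ \cite{Kor}. So in $H_1(\M(Q);\Q)$ the class of $T_{c_k}$ is a linear combination of boundary twists.

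Now $\tau(c)$ is the image of $[\Z^{k-1}]\times[T_{c_k}]$ under $\Z^{k-1}\times\M(Q)\to\M^m_g$. Each boundary twist of $Q$ maps to some $T_{c_i}$ with $i<k$. The corresponding homomorphism from $\Z^k$ thus factors through $\Z^{k-1}$ and contributes zero.
\end{proof}

\begin{theorem}\label{full}
Let $g\geq2$ and $m\geq0$. If $0<k<3g-3$, every homomorphism $\Z^k\to\M^m_g$ induces the zero map on $H_k(-;\Q)$. If $m=0$, the same is true for $k>3g-3$, and the abelian cycles of degree $3g-3$ are spanned by the twist cycles of pants decompositions.
\end{theorem}
\begin{proof}
We first show that every abelian cycle is a linear combination of twist cycles. Passing to a finite index subgroup of $\Z^k$ only rescales the cycle. By the structure of abelian subgroups \cite{BLM}, we may then assume that the image lies in the abelian group generated by the twists about the curves of some multicurve $b$, together with elements $f_i\in\M(P_i)$ supported on distinct pieces $P_i$ of $b$.

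The rational homology of this abelian group is spanned by products of its generators. So the cycle is a combination of images of cross products of one-dimensional classes under
$$\Z^{|b|}\times\prod_i\M(P_i)\longrightarrow\M^m_g ,$$
with at most one class taken from each factor. Write each $[f_i]\in H_1(\M(P_i);\Q)$ as a combination of Dehn twists, and expand. Each term is a twist cycle, or is zero because a curve is repeated. This proves the claim. It also proves the statements about $m=0$, since a multicurve on a closed surface has at most $3g-3$ curves, with equality only for pants decompositions.

Suppose now that some twist cycle of degree $k\geq1$ is nonzero, and choose $u$ which does not vanish on it. By Lemma~\ref{planar}, $x(c)\neq0$ only if all pieces of $c$ are planar. Such a $c$ does not consist of disc curves alone, so $s\geq1$ and Proposition~\ref{tails} applies. The pieces of $\bar c$ are obtained from pieces of $c$ by attaching discs and collars, so they are planar too. Thus there are no one-holed tori, and $k\geq|\bar c|=3g-3$.
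\end{proof}

\begin{cor}\label{amenable}
Let $G$ be an amenable group, a right-angled Artin group, or a pure braid group. For $g\geq2$ and $0<k<3g-3$, every homomorphism $G\to\M^m_g$ is zero on $H_k(-;\Q)$. In particular, for a bundle of closed oriented genus $g$ surfaces over a connected CW complex with amenable fundamental group, every rational characteristic class of degree other than $0$ and $3g-3$ vanishes.
\end{cor}
\begin{proof}
An amenable subgroup of $\M^m_g$ has an abelian subgroup of finite index \cite{McC}. By transfer, its rational homology is spanned by abelian cycles. The homology of a right-angled Artin group is spanned by the tori of its Salvetti complex, and that of a pure braid group is also spanned by tori \cite{Sin}. Now apply Theorem~\ref{full}.
\end{proof}

\section{Comparison to Morita's construction}
Morita's cycles come from the weight two part of an abelianization. We allow the whole abelianization, and show that the classes obtained are still combinations of twist cycles.

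\begin{definition}
Let $H$ be a rational symplectic vector space of dimension $2n$, with symplectic element $\omega\in\bigwedge^2H$. Let
$$\mathfrak a_n^+=\bigoplus_{i\geq1}\big(H^{\otimes i+2}\big)^{\Z/(i+2)}$$
be the Lie algebra of symplectic derivations of positive weight of the free associative algebra on $H$. The $i$th summand has weight $i$.
\end{definition}

\begin{theorem}[Morita \cite{Mor08}; Morita, Sakasai and Suzuki \cite{MSS}]\label{abel}
In any fixed range of weights and for $n$ large, the abelianization of $\mathfrak a_n^+$ is the direct sum of its weight one part and a copy of $\bigwedge^2H/\Q\omega$ in weight two. The map to the second summand contracts the first and third tensor factors.
\end{theorem}

We recall Kontsevich's correspondence \cite{Kon,CV}. For large $n$, the symplectically invariant cochains on $\mathfrak a_n^+$ are spanned by complete contractions of cyclic tensors. The pattern of such a contraction is a ribbon graph $R$, and the contraction corresponds to a multiple of the characteristic function $\Theta_R$ of $R$ on the ribbon graph complex. Cocycles on connected graphs with $v$ vertices, genus $g$ and $m$ faces represent classes in $H_{4g+2m-4-v}(\M^m_g;\Q)_{\mathfrak S_m}$.

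This last identification uses the ribbon graph spine \cite{Har,Pen}, a contractible complex on which the mapping class group acts with finite stabilizers. It has a cell for each ribbon graph embedded as a deformation retract of $S$. The cell is a product of associahedra, one for each vertex, and its faces are the expansions of the graph. The cochain $\Theta_R$ corresponds to a multiple of the cell of $R$.

\begin{definition}\hspace{1em}
\begin{enumerate}
\item A class in $H_k(\M^m_g;\Q)_{\mathfrak S_m}$ is \emph{of Morita type} if it is represented by the restriction, to connected graphs of genus $g$ with $m$ faces, of an invariant cocycle pulled back from the abelianization of $\mathfrak a_n^+$.

\item A \emph{bead} is a four-valent vertex at which a loop joins two opposite half-edges. A connected ribbon graph is \emph{beaded} if every vertex is trivalent or is a bead.
\end{enumerate}
\end{definition}

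The classes studied in \cite{Con} belong to the circular chains of beads, which have genus one. The next proposition holds in every genus.

\begin{prop}\label{beads}
For $k\geq1$, a class of Morita type in $H_k(\M^m_g;\Q)_{\mathfrak S_m}$ is a linear combination of images of twist cycles $\tau(c)$ for which every piece of $c$ contains a puncture.
\end{prop}
\begin{proof}
By Theorem~\ref{abel} and the invariant theory of the symplectic group, an invariant cocycle pulled back from the abelianization is a combination of complete contractions of cubic and quartic tensors. In each of these, every quartic tensor has its first slot contracted with its third. So a class of Morita type is a combination of the $\Theta_R$ for beaded graphs $R$.

If $R$ has $a$ trivalent vertices and $l$ beads, its Euler characteristic gives $4g+2m-4=a+2l$. Hence the homological degree is $l$, and so $l=k$. The cell of $R$ is a $k$-cube, with one interval for each bead.

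The loops at the beads are disjoint simple closed curves $c_1,\dots,c_k$ in $S$. At the $i$th bead, one edge arrives at $c_i$ from each side. The two ends of the $i$th interval are obtained by sliding the foot of one of these edges along $c_i$, slightly forwards or slightly backwards. The two resulting embedded graphs differ by sliding that foot once around $c_i$, that is, by the twist $T_{c_i}$.

Thus $T_{c_i}$ identifies the $i$th pair of opposite faces of the cube. The translates of the cube then define a $\Z^k$-equivariant map from $\mathbb R^k$ to the spine, and $\Theta_R$ represents a multiple of the class of the corresponding torus. This class is $\pm\tau(c_1,\dots,c_k)$ if the loops form a multicurve, and is zero otherwise. Finally, each component of the complement of the loops contains a face of $R$, and hence a puncture.
\end{proof}

\begin{cor}\label{morita}
Let $g\geq2$ and $k\geq1$. Every class of Morita type in $H_k(\M^m_g;\Q)_{\mathfrak S_m}$ is zero unless
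$$3g-3\leq k\leq g-1+m .$$
In particular, there are no nonzero classes of Morita type in positive degree when $m<2g-2$.
\end{cor}
\begin{proof}
The lower bound follows from Proposition~\ref{beads} and Theorem~\ref{full}. For the upper bound, suppose every piece of $c$ contains a puncture. Then the dual graph of $c$ has at most $m$ vertices, and its first Betti number is at most $g$. So it has at most $g-1+m$ edges.
\end{proof}

The bound on the number of punctures can be attained. Take a connected trivalent graph of rank $g$, give it any ribbon structure, and put one bead on each edge. The loops at the beads cut the resulting surface into $2g-2$ once-punctured pairs of pants. The characteristic function of this graph is of Morita type. Indeed, contracting the first and third factors of a cyclic quartic tensor always gives a traceless element of $\bigwedge^2H$, so nothing is lost on passing to $\bigwedge^2H/\Q\omega$.

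Filling in the punctures sends the corresponding torus to the twist cycle of the pants decomposition dual to the original graph. So for $m=2g-2$, the classes of Morita type map onto the span of all abelian cycles of positive degree of the closed surface. In genus three, the tetrahedron gives in this way a nonzero class in $H_6(\M^4_3;\Q)_{\mathfrak S_4}$.

\end{document}
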